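\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}\newcommand{\op}{\mathrm{op}}
\newcommand{\Se}{\mathsf S}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Perf}{Perf}
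\DeclareMathOperator{\Mot}{Mot}\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\NChow}{NChow}\DeclareMathOperator{\NNum}{NNum}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator*{\colim}{colim}
\newcommand{\uHom}{\underline{\Hom}}

\title[Non-geometric smooth proper dg categories]
{Non-geometric smooth proper dg categories:\\
every mixed noncommutative motive is a Chow motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field we construct a smooth proper $\Z$-graded dg category with
$K_{-1}\neq0$. It does not embed in the derived category of any smooth proper
variety, which answers a question of Orlov. We then prove that noncommutative
Chow motives are closed under shifts and cones, so that they coincide with
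Kontsevich's mixed noncommutative motives. It follows that the noncommutative
Weil conjecture, the noncommutative standard conjecture~D, the noncommutative
nilpotence conjecture and the purity of noncommutative Hodge structures all
fail. In characteristic zero, classifying the simple noncommutative numerical
motives is a wild problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. Following Kontsevich \cite{Ko}, smooth proper dg categories
over $k$ are regarded as noncommutative smooth proper varieties. They give rise
to the categories $\NChow(k)$ and $\NNum(k)$ of noncommutative Chow motives and
numerical motives. Tabuada and Van den Bergh \cite{TVdB} set the goal of finding
a simple and explicit model of $\NNum(k)$, and reached it for the subcategory of
separable algebras. The first question this goal raises is whether smooth proper
dg categories give anything beyond what smooth proper varieties give.

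\subsection*{What was known}
Call a smooth proper dg category \emph{geometric} if it embeds fully faithfully
in $\Perf(Y)$ for a smooth projective scheme $Y$. Orlov asked whether a
non-geometric one exists \cite[\S4]{Or1}. Under mild hypotheses on $k$, the
following are known to be geometric: gluings of geometric categories \cite{Or1},
smooth finite-dimensional dg algebras \cite{Or2}, smooth proper connective dg
algebras \cite{RS}, derived categories of smooth projective Deligne--Mumford
stacks \cite{BLS}, and phantom categories \cite{Ef2}. In the other direction,
Efimov \cite{Ef1} found a proper dg algebra with no embedding in a smooth proper
category, and a smooth dg category with no smooth compactification. Neither
example is both smooth and proper.

Several conjectures predict that all smooth proper dg categories behave like
pure motives. Their negative $K$-groups are expected to vanish (see
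\cite[\S4.5]{Bl}). Their periodic cyclic homology should carry a pure Hodge
structure \cite[\S2.2]{KKP}. They should satisfy analogues of the Weil conjecture
(Kontsevich; see \cite{Ta2}), of standard conjecture~D \cite{MT2}, and of
Voevodsky's nilpotence conjecture \cite{BMT}. Many cases are proved in
\cite{BMT,Ta2}. To my knowledge, Orlov's question and these conjectures were open.

\subsection*{Results}
Let $U$ be the universal localizing invariant of dg categories that commutes
with filtered colimits. It takes values in a tensor triangulated category
$\Mot(k)$ with unit $\one=U(k)$. The category $\NChow(k)$ is the full subcategory
of direct summands of the objects $U(\cA)$ with $\cA$ smooth and proper. The thick
triangulated subcategory it generates is Kontsevich's category $\KMM(k)$ of mixed
noncommutative motives \cite[\S8]{CT}. Throughout, $K$-theory is nonconnective.

\begin{mainthm}\label{A}
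Over every field $k$ there is a smooth proper dg category $\cA$ such that
$\one[-1]$ is a direct summand of $U(\cA)$. Consequently:
\begin{enumerate}
\item $\Z$ is a direct summand of $K_{-n}(\cA^{\otimes n})$ for every $n\geq1$.
\item $\cA$ has no fully faithful dg embedding in $\Perf(Y)$ for any smooth
proper scheme $Y$. Nor does it embed in $\Perf(\cE)$ if $\cE$ is proper and
$\Perf(\cE)$ has a bounded $t$-structure.
\item Even in $\NNum(k)_\Q$, the motive of $\cA$ is not a direct summand of the
motive of a smooth proper scheme.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
Over every field $k$, the subcategory $\NChow(k)\subset\Mot(k)$ is closed under
shifts and cones. That is,
\[ \NChow(k)=\KMM(k). \]
\end{mainthm}

For example, every higher $K$-group of a smooth proper variety is a direct
summand of $K_0$ of a smooth proper dg category. For perfect $k$, Voevodsky's
rational geometric motives modulo $\Q(1)[2]$ embed fully faithfully in
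$\KMM(k)_\Q$ by \cite{Ta1}, so all of them become noncommutative Chow motives.

The next result shows what any model of $\NNum(k)$ has to contain.

\begin{mainthm}\label{C}
Let $k$ have characteristic zero and let $n\geq 1$. There is an injection from
the isomorphism classes of indecomposable finite-dimensional modules over the
free algebra $\Q\langle x_1,\dots,x_n\rangle$ to the isomorphism classes of
\emph{simple} objects of $\NNum(k)_\Q$. Every finite-dimensional division algebra
over $\Q$ is the endomorphism algebra of a simple object of $\NNum(k)_\Q$.
\end{mainthm}

\begin{mainthm}\label{D}
Each of the following fails for some smooth proper dg category.
\begin{enumerate}
\item The noncommutative Weil conjecture of \cite{Ta2}, over every finite field.
\item The noncommutative standard conjecture D of \cite{MT2}, and the nilpotence
conjecture of \cite{BMT}, over every field of characteristic zero.
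\item The conjecture of \cite{KKP} that, over $\mathbb C$, the Hodge filtration
on periodic cyclic homology underlies a functorial pure $\Q$-Hodge structure.
\end{enumerate}
\end{mainthm}

Nothing here affects these conjectures for geometric categories. We also do not
decide whether $\KMM(k)$ is generated by the motives of varieties.

\subsection*{The idea}
This paragraph is motivation only. An Inoue--Hirzebruch surface \cite{In} has
$b_1=1$, so its cohomology is not pure. Its derived category is of no use to us,
because a compact complex manifold whose derived category is smooth and proper is
algebraic \cite{TV2}. However, a non-archimedean analogue of this surface has a
formal model which is the quotient of an infinite toric scheme by $\Z$, as in
Mumford's construction \cite{Mu}. Matrix factorizations see only a neighbourhood
of the critical locus and are generated by sheaves on that locus. They therefore
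give a smooth proper category even when the formal model is not algebraizable. In
general this category is only $\Z/2$-graded. Our model has the special feature
that the $\Z$-action commutes with a one-parameter group scaling the potential,
and this lifts the grading to $\Z$. The Tate curve has no such one-parameter group.

Our local arguments adapt known proofs of smoothness for matrix factorizations
\cite{Dy,LP,Pr}, with gradings as in \cite{Se}. Twisting an orbit category by an
autoequivalence is analogous to Kartal's mapping tori \cite{Ka}.
Lemma~\ref{bhs} is a form of the twisted Bass--Heller--Swan theorem \cite{FH,Gr}.
We prove everything we need about matrix factorizations and use no formal or
analytic geometry.

\section{Conventions}

All dg categories are small, $k$-linear and cohomologically $\Z$-graded. A dg
category is \emph{proper} if each Hom complex has finite-dimensional total
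cohomology, and \emph{smooth} if its diagonal bimodule is perfect. A bimodule
$N(x,y)$ is contravariant in $x$ and covariant in $y$. Tensor products over a dg
category are derived and computed by the bar construction, with
$(M\otimes_\cD N)(x,y)=M(-,y)\otimes_\cD N(x,-)$. A \emph{functor} $\cA\to\cB$ is
a quasi-functor $\Perf(\cA)\to\Perf(\cB)$. An \emph{automorphism} is a strictly
invertible dg functor.

A module over a smooth dg category is perfect if all its values have
finite-dimensional total cohomology \cite[Lemma~2.8]{TV1}. Hence a functor $F$
from a smooth category to a proper one has a right adjoint $F^R$. Functors between
smooth proper categories are the same as perfect bimodules. Such categories have
Serre autoequivalences $\Se$, and Serre duality gives
$F^{RR}\simeq \Se F\Se^{-1}$.

We use the following properties of $U$ \cite[\S\S7--8]{CT}. It is Morita
invariant and symmetric monoidal, and it takes exact sequences of dg categories
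to triangles. It is additive on semiorthogonal decompositions and on exact
triangles of functors. If $\cA$ is smooth and proper, then $U(\cA)$ has dual
$U(\cA^\op)$, and
\begin{equation}\label{corep}
\Hom(U(\cA)[n],U(\cB))=K_n(\cA^\op\otimes\cB)
\qquad\text{for all $\cB$ and all $n\in\Z$.}
\end{equation}
We often write $F$ for $U(F)$.

\begin{lemma}\label{retract}
In a triangulated category, if a morphism $a$ is a retract of a morphism $b$ in
the category of arrows, then $\Cone(a)$ is a direct summand of $\Cone(b)$.
\end{lemma}

\begin{proof}
Complete the two commutative squares to morphisms of triangles. The composite
$\Cone(a)\to\Cone(b)\to\Cone(a)$ is an isomorphism by the five lemma.
\end{proof}

\section{A toric scheme with a potential}

Define $u_i\in\Z^2$, for $i\in\Z$, by $u_0=(1,0)$, $u_1=(0,1)$ and
$u_{i+2}=u_{i+1}+u_i$. Each pair $u_i,u_{i+1}$ is a basis. In the lattice
$L=\Z^2\oplus\Z\oplus\Z$ put
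\[
v_i=(u_i,0,1),\qquad h_i=(u_i,0,0),\qquad b_\pm=(0,\pm1,1),\qquad e=(0,0,1).
\]
We call the last two coordinates the \emph{middle coordinate} and the
\emph{height}. Let $\gamma$ be the automorphism of $L$ which sends $u_i$ to
$u_{i+2}$ and is the identity on $\Z\oplus\Z$. Let
$\Gamma=\langle\gamma\rangle\cong\Z$. This group fixes $b_\pm$ and $e$ and
preserves the height.

Let $\Sigma_0$ consist of the cones
\begin{equation}\label{cones}
\langle v_i,v_{i+1},v_{i+2}\rangle,\qquad
\langle v_i,v_{i+2},h_{i+2}\rangle,\qquad
\langle v_i,h_i,h_{i+2}\rangle\qquad(i\in\Z)
\end{equation}
and their faces. Let $\Sigma$ consist of the cones $\sigma$,
$\langle\sigma,b_+\rangle$ and $\langle\sigma,b_-\rangle$ with
$\sigma\in\Sigma_0$. We call the vectors $v_i,h_i,b_\pm$ \emph{rays}. Let
$P\subset\Sigma$ be the set of cones containing at least one $v_i$.

\begin{lemma}\label{fan}
\begin{enumerate}
\item $\Sigma$ is a $\Gamma$-invariant fan of unimodular cones.
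\item Each $v_i$ and each $h_i$ lies in finitely many cones. The cones containing
$v_i$ cover a neighbourhood of $v_i$ in $L_\R$.
\item $\Gamma$ acts freely on $P$. It has finitely many orbits on the set of
pairs $(\sigma,\tau)$ with $\sigma\cap\tau\in P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e=v_i+v_{i+1}-v_{i+2}=v_i-h_i$ for all $i$. So each triple in
\eqref{cones} generates $\Z^2\oplus0\oplus\Z$, and adding $b_\pm$ gives a basis
of $L$.

Let $\lambda=(1+\sqrt5)/2$. Choose linear coordinates $(x,y)$ on $\R^2$ in which
$u_i=(\lambda^i,(-\lambda)^{-i})$. The polygonal line through the $u_i$ with $i$
even is the graph of a positive decreasing function on $x>0$. The line through
those with $i$ odd is the graph of a negative increasing function. The zigzag
through all the $u_i$ cuts the region between these two graphs into the triangles
$u_iu_{i+1}u_{i+2}$. The rest of the half-plane $x>0$ is tiled by the truncated
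sectors
\[ \{su_i+tu_{i+2}: s,t\geq0,\ s+t\geq1\}, \]
and the half-line $s=1$ cuts each sector in two. The triangles and these two
kinds of pieces are exactly the slices at height one of the cones \eqref{cones}.
At height zero, the nonzero cones are $\langle h_i\rangle$ and
$\langle h_i,h_{i+2}\rangle$, and they tile two open quadrants.

Thus distinct cones of $\Sigma_0$ have disjoint relative interiors, and the six
maximal cones at $v_i$ cover a neighbourhood of $v_i$ in $\R^2\oplus0\oplus\R$.
A vector with middle coordinate $\pm j$, where $j>0$, is uniquely $jb_\pm$ plus a
vector with middle coordinate zero. Hence both statements pass to $\Sigma$. A
collection of simplicial cones, closed under faces, whose relative interiors are
disjoint is a fan. This proves (1) and (2). A nontrivial element of $\Gamma$
fixes no nonempty finite set of $v_i$'s, so the action on $P$ is free. A pair as
in (3) can be translated so that both cones contain $v_0$ or both contain $v_1$.
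\end{proof}

Let $X$ be the toric scheme of $\Sigma$; see \cite{Fu} for the standard facts
used below. It is smooth, separated and locally of finite type, with charts
$X_\sigma=\Spec R_\sigma$. The ring $R_\sigma$ is a polynomial ring in monomials
$x_r$, one for each ray $r\in\sigma$, over a Laurent polynomial ring. The
monomial $x_r$ is a local equation of the toric divisor $D_r$. The ring
$R_{\sigma\cap\tau}$ is obtained from $R_\sigma$ by inverting the $x_r$ with
$r\notin\tau$, and it is a quotient of $R_\sigma\otimes R_\tau$. By
Lemma~\ref{fan}(2), \emph{each $D_{v_i}$ is a proper variety}.

Grade the rings $R_\sigma$ by $\deg\chi^m=2\langle m,e\rangle$. Let $W$ be the
character given by the height. Then
\[ \deg W=2,\qquad \dv W=D_{b_+}+D_{b_-}+\sum_iD_{v_i}. \]
The group $\Gamma$ preserves both $W$ and the grading. Put
$t_\sigma=\prod_{v_i\in\sigma}x_{v_i}$, so that $t_\sigma=1$ for $\sigma\notin P$.

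\begin{lemma}\label{jac}
There is a homogeneous derivation $\theta$ of $R_\sigma$ with $\theta(W)=t_\sigma$.
\end{lemma}

\begin{proof}
If $\sigma$ contains $b\in\{b_+,b_-\}$, then $W=zx_bt_\sigma$ for an invertible
monomial $z$. Take $\theta=z^{-1}\partial/\partial x_b$. Otherwise
$W=zt_\sigma$, and we take $\theta(\chi^m)=z^{-1}\langle m,e\rangle\chi^m$.
\end{proof}

\section{Factorizations with finite support}

\subsection{Factorizations}
Let $R$ be a commutative $k$-algebra graded in even degrees, and let $w\in R$
have degree $2$. A \emph{factorization} of $w$ is a graded $R$-module with an
$R$-linear map $d$ of degree $1$ such that $d^2=w$. With the usual signs,
potentials add under $\otimes$ and subtract under $\Hom$. In particular, $\Hom_R$
between two factorizations of $w$ is a $\Z$-graded complex. A graded module
killed by $w$ is a factorization with $d=0$.

\begin{lemma}\label{null}
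Let $M$ be a factorization of $w$ which is projective as a graded module, and let
$\theta$ be a homogeneous derivation of $R$. Then $\theta(w)$ acts on $M$ by an
$R$-linearly null-homotopic map.
\end{lemma}

\begin{proof}
By projectivity there is a homogeneous $k$-linear map $\nabla\colon M\to M$ with
$\nabla(am)=\theta(a)m+a\nabla m$. The map $s=\nabla d-d\nabla$ is $R$-linear, and
$ds+sd=\nabla w-w\nabla=\theta(w)$.
\end{proof}

A \emph{factorization on $X$} is a family $M=(M_\sigma)_{\sigma\in\Sigma}$ of
factorizations of $W$ over the rings $R_\sigma$, with transitive isomorphisms
$R_\rho\otimes_{R_\sigma}M_\sigma\cong M_\rho$ for $\rho\subset\sigma$. It is
\emph{locally free} if each $M_\sigma$ is a graded free module of finite rank.
The \emph{support} of a locally free factorization $E$ is
\[ \Supp E=\{\sigma: E_\sigma\text{ is not contractible}\}. \]
It is closed under passing to larger cones. By Lemmas~\ref{jac} and~\ref{null}
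it is contained in $P$. We write
$\uHom(E,M)(\sigma)=\Hom_{R_\sigma}(E_\sigma,M_\sigma)$.

For a divisor $D=\sum a_rD_r$, possibly an infinite sum, let $\cO(D)_\sigma$ be
the graded submodule $\prod_{r\in\sigma}x_r^{-a_r}R_\sigma$ of $k[L^\vee]$, and
put $M(D)=M\otimes\cO(D)$. Twisting does not change supports. Adding $\dv\chi^m$
to $D$ changes $M(D)$ only by an even shift.

For a ray $r$ of height one, let $G_r=\cO(-D_r)[1]\oplus\cO$. Its differential
consists of the inclusion $\cO(-D_r)\to\cO$ and of $W\colon\cO\to\cO(-D_r)$.
For a cone $\rho$ containing such a ray $r$, put
\[
G_\rho=G_r\otimes\bigotimes_{r'\in\rho,\ r'\neq r}\Cone\bigl(\cO(-D_{r'})\to\cO\bigr).
\]
Let $\cO_\rho$ be the structure sheaf of $\bigcap_{r'\in\rho}D_{r'}$, which is
killed by $W$.

\begin{lemma}\label{koszul}
Every cone in $\Supp G_\rho$ contains $\rho$. For $E$ locally free and any $D$
and $\sigma$, the natural map
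$\uHom(E,G_\rho(D))(\sigma)\to\uHom(E,\cO_\rho(D))(\sigma)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
If some ray of $\rho$ is not in $\sigma$, then the corresponding tensor factor of
$G_\rho$ is contractible over $R_\sigma$, and $(\cO_\rho)_\sigma=0$. Suppose
$\rho\subset\sigma$. The surjection $G_r\to\cO_{D_r}$ has the contractible kernel
$\cO(-D_r)[1]\oplus\cO(-D_r)$. Tensoring $\cO_{D_r}$ with the other factors gives
the finite Koszul resolution of $\cO_\rho$. The claim follows because
$\Hom_{R_\sigma}(E_\sigma,-)$ is exact.
\end{proof}

In particular, $G_\rho$ has finite support if $\rho$ contains some $v_i$ or $h_i$.

\subsection{The category $\cC$}
Call $\Omega\subset P$ \emph{open} if $\sigma\in\Omega$, $\rho\in P$ and
$\rho\subset\sigma$ imply $\rho\in\Omega$. For $\sigma\in\Sigma$ let
$\Omega_\sigma=\{\rho\in P:\rho\subset\sigma\}$. Then
$\Omega_\sigma\cap\Omega_\tau=\Omega_{\sigma\cap\tau}$, and $\Omega_\sigma$ is
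empty for $\sigma\notin P$. For a presheaf $H$ of complexes on $P$, let
\[
C(\Omega,H)=\bigoplus_{\ell=0}^{3}\
\prod_{\sigma_0\supsetneq\dots\supsetneq\sigma_\ell\text{ in }\Omega}
H(\sigma_\ell)[-\ell]
\]
be the usual total cochain complex, which computes the homotopy limit of $H$ over
$\Omega$. It is exact in $H$ and preserves quasi-isomorphisms. For $\sigma\in P$
the map $H(\sigma)\to C(\Omega_\sigma,H)$ is a quasi-isomorphism. A chain in
$\Omega\cup\Omega'$ lies in $\Omega$ or in $\Omega'$, so there is an exact sequence
\begin{equation}\label{mv}
0\to C(\Omega\cup\Omega',H)\to C(\Omega,H)\oplus C(\Omega',H)
\to C(\Omega\cap\Omega',H)\to0.
\end{equation}

The group $\Gamma$ acts on factorizations by transport of structure. Fix a
$\Gamma$-stable set of locally free factorizations with finite support which
meets every isomorphism class. Let $\cC(\Omega)$ be the dg category with these
objects, with
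\[ \cC(\Omega)(E,F)=C(\Omega,\uHom(E,F)), \]
and with composition given by the cup product. Restriction to a smaller open set
is a dg functor. Put
\[ \cC=\cC(P),\qquad \cC_\sigma=\cC(\Omega_\sigma). \]
Then $\gamma$ acts on $\cC$ as an automorphism.

Let $\MF_\sigma$ have the same objects and the Hom complexes
$\uHom(E,F)(\sigma)$. The dg functors $\MF_\sigma\to\cC_\sigma$ are
quasi-equivalences and commute with restriction. For $\sigma\notin P$, all Hom
complexes on both sides are acyclic.

\begin{proposition}\label{finite}
If $E,F$ are locally free and one of them has finite support, then
$C(P,\uHom(E,F))$ has finite-dimensional total cohomology.
\end{proposition}

\begin{proof}
The modules $\cH(\sigma)=H^*(\uHom(E,F)(\sigma))$ form a coherent sheaf $\cH$ on
$X$. They vanish for all but finitely many $\sigma$, and $t_\sigma$ kills
$\cH(\sigma)$ by Lemmas~\ref{jac} and~\ref{null}. So $\cH$ is killed by a finite
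product of ideals of divisors $D_{v_i}$. It therefore has a finite filtration in
which each quotient $\cF$ is a coherent sheaf on a single $D_{v_i}$.

Only chains of cones containing $v_i$ contribute to $C(P,\cF)$. These cones index
a finite affine cover of $D_{v_i}$ that is closed under intersection. Hence
$C(P,\cF)$ computes $H^*(D_{v_i},\cF)$, which is finite-dimensional because
$D_{v_i}$ is proper. The finite filtration by $\ell$ gives a spectral sequence
from $H^*C(P,\cH)$ to $H^*C(P,\uHom(E,F))$, and the result follows.
\end{proof}

\begin{proposition}\label{local}
For $\sigma,\tau\in P$, restriction and composition give a quasi-isomorphism
$\cC_\tau\otimes_\cC\cC_\sigma\to\cC_{\sigma\cap\tau}$.
\end{proposition}

\begin{proof}
Fix objects $E,F$. Let $D=\sum_{r\notin\tau}D_r$ and $F_n=F(nD)$. The maps
$F=F_0\to F_1\to\cdots$ are isomorphisms over the faces of $\tau$. So for every
open $\Omega$, restriction gives a map
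\[
a_\Omega\colon\colim_n\cC(\Omega)(E,F_n)\longrightarrow
\cC(\Omega\cap\Omega_\tau)(E,F).
\]
For $\Omega=\Omega_\rho$ this is a quasi-isomorphism, because
$\colim_n(F_n)_\rho=F_{\rho\cap\tau}$. By \eqref{mv} and induction on $|\Omega|$,
it is a quasi-isomorphism for every finite $\Omega$. If $\Omega$ misses
$\Supp E$, both sides are acyclic. Since $P$ is the union of the open set
$P\smallsetminus\Supp E$ and a finite open set, \eqref{mv} shows that $a_P$ is a
quasi-isomorphism.

Thus the right $\cC$-module $\cC_\tau(-,F)$ is quasi-isomorphic to
$\colim_n\cC(-,F_n)$. Tensoring with $\cC_\sigma(E,-)$ identifies the map in the
statement with $a_{\Omega_\sigma}$.
\end{proof}

\begin{proposition}\label{perfect}
For $\sigma,\tau\in P$, the $\cC_\tau$-$\cC_\sigma$-bimodule
$\cC_{\sigma\cap\tau}$ is perfect.
\end{proposition}

\begin{proof}
We may replace each $\cC_\rho$ by $\MF_\rho$. Let $T=R_\sigma\otimes R_\tau$ and
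$w=W\otimes1-1\otimes W$. A finitely generated factorization $M$ of $w$ over $T$
defines an $\MF_\tau$-$\MF_\sigma$-bimodule
\[ B_M(E,F)=\Hom_{R_\sigma}(E_\sigma,M)\otimes_{R_\tau}F_\tau. \]
The construction is exact in $M$ and preserves homotopies. The bimodule in the
statement is $B_M$ for $M=R_{\sigma\cap\tau}$, which is a quotient of $T$ killed
by $w$. We show in five steps that every $B_M$ is perfect.

\emph{Step 1.} Let $M=T_{ij}:=R_\sigma/(x_{v_i})\otimes R_\tau/(x_{v_j})$, with
$v_i\in\sigma$ and $v_j\in\tau$. Then
\[
B_M(E,F)=\Hom_{R_\sigma}\bigl(E_\sigma,R_\sigma/(x_{v_i})\bigr)
\otimes_k F_\tau/x_{v_j}F_\tau .
\]
By Lemma~\ref{koszul} the first factor is quasi-isomorphic to
$\MF_\sigma(E,G_{v_i})$. Define $G^-$ like $G_{v_j}$, with $-W$ in place of $W$.
Its dual $G'$ is a locally free factorization of $W$ with finite support. The map
$\MF_\tau(G',F)=G^-_\tau\otimes F_\tau\to F_\tau/x_{v_j}F_\tau$ is surjective with
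contractible kernel. Hence $B_M$ is quasi-isomorphic to a representable bimodule.

\emph{Step 2.} Let $M$ be a graded $T_{ij}$-module with $d=0$. Since $T_{ij}$ is
smooth over $k$, the module $M$ has a finite resolution by direct summands of
finite sums of shifts of $T_{ij}$. Apply Step~1.

\emph{Step 3.} Let $M$ be killed by $t=t_\sigma\otimes1$ and $t'=1\otimes t_\tau$.
Multiplying successively by the factors of $t$ and $t'$ gives a finite filtration
of $M$ in which each quotient $M'$ is a module over some $T_{ij}$. On $M'$ we have
$d^2=0$, so both $\ker d$ and $M'/\ker d$ have zero differential. Apply Step~2.

\emph{Step 4.} Let $M$ be projective over $T$. By Lemmas~\ref{jac}
and~\ref{null}, $t$ and $t'$ act on $M$ by $T$-linearly null-homotopic maps. As
$t$ is injective on $M$, the bimodule $B_{M/tM}$ is the cone of a zero map to
$B_M$ in the derived category. So it has $B_M$ as a direct summand. The element
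$t'$ is injective and null-homotopic on $M/tM$. So $B_{M/tM}$ is in turn a direct
summand of $B_{M/(t,t')M}$. Apply Step~3.

\emph{Step 5.} Let $M$ be arbitrary. A surjection $Q\to M$ from a graded free
module of finite rank extends to a surjection of factorizations
$Q\oplus dQ\to M$. Here $dQ$ is a shifted copy of $Q$, and $d(dq)=wq$. Repeat with
the kernel. Since $T$ has finite global dimension, we reach a projective kernel
after finitely many steps. Apply Step~4.
\end{proof}

\section{The orbit category is smooth and proper}

For a dg category $\cD$ with an automorphism $g$, the \emph{orbit category}
$\cD/g$ has the same objects as $\cD$, and
\[ (\cD/g)(x,y)=\bigoplus_{n\in\Z}\cD(x,g^ny). \]
The composite of $a\in\cD(x,g^ny)$ and $a'\in\cD(y,g^mz)$ is $g^n(a')\,a$.

\begin{theorem}\label{sp}
Let $\cB$ be a smooth proper dg category with an automorphism $\varphi$. Then
$\cA(\cB,\varphi):=(\cC\otimes\cB)/(\gamma\otimes\varphi)$ is smooth and proper.
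\end{theorem}

\begin{proof}
For $E,F\in\cC$ and $|n|\gg0$, the supports of $E$ and $\gamma^nF$ are disjoint,
so $\cC(E,\gamma^nF)$ is acyclic. With Proposition~\ref{finite} this gives
properness.

Put $\cD=\cC\otimes\cB$, $\cD_\sigma=\cC_\sigma\otimes\cB$ and
$g=\gamma\otimes\varphi$, and let $\Gamma$ act on $\cD$ through $g$. An
\emph{equivariant bimodule} is a module over $(\cD\otimes\cD^\op)/(g\otimes g)$.
Extension of scalars from this category to $(\cD/g)\otimes(\cD/g)^\op$ is
induction from the diagonal subgroup of $\Gamma\times\Gamma$. It sends $N$ to
$(x,y)\mapsto\bigoplus_nN(x,g^ny)$, so it sends $\cD$ to the diagonal bimodule of
$\cD/g$. Extension of scalars preserves compact objects. It therefore suffices to
show that the functor $\RHom_\Gamma(\cD,-)$ on equivariant bimodules preserves
direct sums.

Filter $\cC$ by the length $\ell$ of chains. This is a finite filtration by
equivariant sub-bimodules. The $\ell$-th quotient is the product, over the chains
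$c=(\sigma_0\supsetneq\dots\supsetneq\sigma_\ell)$, of the bimodules
$\uHom(-,-)(\sigma_\ell)[-\ell]$. Let $M_c$ be the tensor product of this factor
with the diagonal bimodule of $\cB$. It has two properties.
\begin{enumerate}
\item[(a)] $M_c$ is the restriction of a bimodule over $\cD_{\sigma_0}$, because
the chain $c$ lies in $\Omega_{\sigma_0}$.
\item[(b)] For a fixed object $x$, the modules $M_c(x,-)$ and $M_c(-,x)$ are
acyclic for all but finitely many $c$. Indeed, they are acyclic unless
$\sigma_\ell$, and hence all of $c$, lies in the support of the $\cC$-component
of $x$.
\end{enumerate}
By (b), the $\ell$-th quotient of $\cD$ is quasi-isomorphic to $\bigoplus_cM_c$.
Hence every equivariant bimodule $N\simeq\cD\otimes_\cD N\otimes_\cD\cD$ has a
finite filtration, natural in $N$, with quotients
\[
Q_{\ell,\ell'}(N)=\bigoplus_{c,c'}N_{c,c'},\qquad
N_{c,c'}=M_c\otimes_\cD N\otimes_\cD M_{c'}.
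\]
Here $c$ and $c'$ run over the chains of lengths $\ell$ and $\ell'$. It suffices
to show that $N\mapsto\RHom_\Gamma(\cD,Q_{\ell,\ell'}(N))$ preserves direct sums.

By (b) again, the map $\bigoplus N_{c,c'}\to\prod N_{c,c'}$ is a
quasi-isomorphism. The group $\Gamma$ permutes the pairs $(c,c')$ freely, so the
product is coinduced from the trivial group. Therefore, naturally in $N$,
\begin{equation}\label{prod}
\RHom_\Gamma(\cD,Q_{\ell,\ell'}(N))\simeq
\prod_{(c,c')\bmod\Gamma}\RHom_{\cD\text{-}\cD}(\cD,N_{c,c'}).
\end{equation}
Let $\tau$ and $\sigma$ be the largest cones of $c$ and $c'$. By (a), $N_{c,c'}$
is the restriction of a $\cD_\tau$-$\cD_\sigma$-bimodule. By adjunction and
Proposition~\ref{local}, the corresponding factor of \eqref{prod} is
\[
\RHom_{\cD_\tau\text{-}\cD_\sigma}(\cD_\tau\otimes_\cD\cD_\sigma,N_{c,c'})
\simeq
\RHom_{\cD_\tau\text{-}\cD_\sigma}(\cC_{\sigma\cap\tau}\otimes\cB,N_{c,c'}).
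\]
The bimodule $\cC_{\sigma\cap\tau}\otimes\cB$ is perfect, by
Proposition~\ref{perfect} and the smoothness of $\cB$. So each factor preserves
direct sums in $N$. The factor vanishes unless $\sigma\cap\tau\in P$, and by
Lemma~\ref{fan}(3) this leaves finitely many factors.
\end{proof}

\section{An invariant class}

The factorization $G_{b_+}$ is locally free and $\Gamma$-invariant. Its support
is infinite, but Proposition~\ref{finite} still gives a functor
\[
\Phi\colon\cC\to\Perf(k),\qquad\Phi(E)=C(P,\uHom(G_{b_+},E)),
\]
and $\Phi\circ\gamma\cong\Phi$.

\begin{proposition}\label{class}
There is a class $\xi\in K_0(\cC)$ with $\gamma\xi=\xi$ and $\Phi(\xi)=1$ in
$K_0(k)=\Z$.
\end{proposition}

\begin{proof}
Any factorization $M$ on $X$ defines a right $\cC$-module $C(P,\uHom(-,M))$, and
this construction is exact in $M$. When the module is perfect, write $[M]$ for its
class. By Lemma~\ref{koszul}, $[\cO_\rho(D)]$ is defined and equals $[G_\rho(D)]$
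whenever $\rho$ contains a ray of height one and contains some $v_i$ or $h_i$.
This class is unchanged when $\dv\chi^m$ is added to $D$. It also does not depend
on the coefficients in $D$ of the rays that share no cone with $\rho$.

For a nonzero cone $\rho\in\Sigma_0$ put
\[
\kappa(\rho,D)=[\cO_{\langle\rho,b_+\rangle}(D)]-[\cO_{\langle\rho,b_-\rangle}(D)].
\]
Suppose $\rho$ contains some $v_i$. Then $W$ kills $\cO_\rho$, so
$[\cO_{\langle\rho,b_\pm\rangle}(D)]=[\cO_\rho(D)]-[\cO_\rho(D-D_{b_\pm})]$.
The divisor $D_{b_+}-D_{b_-}$ is that of the character given by the middle
coordinate. Hence
\begin{equation}\label{vanish}
\kappa(\rho,D)=0\qquad\text{if $\rho$ contains some $v_i$.}
\end{equation}

The rays adjacent to $h_2$ in $\Sigma_0$ are $h_0,h_4,v_0,v_2$. For each such ray
$r$, restriction to $D_r$ gives exact sequences, and so
\begin{equation}\label{step}
\kappa(\langle h_2\rangle,D)-\kappa(\langle h_2\rangle,D-D_r)
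=\kappa(\langle h_2,r\rangle,D).
\end{equation}
By \eqref{vanish} and \eqref{step}, $\kappa(\langle h_2\rangle,D)$ does not depend
on the coefficients of $v_0$ and $v_2$. It therefore depends only on the
coefficients of $h_0,h_2,h_4,b_+,b_-$.

We have $u_0=(1,0)$, $u_2=(1,1)$ and $u_4=(2,3)$. On the five rays just listed,
the linear form $m=((-1,1),0,0)$ takes the values $-1,0,1,0,0$. Adding
$\dv\chi^m$ to $-D_{h_4}$ thus gives
$\kappa(\langle h_2\rangle,-D_{h_4})=\kappa(\langle h_2\rangle,-D_{h_0})$. By
\eqref{step} with $D=0$,
\[ \kappa(\langle h_2,h_4\rangle,0)=\kappa(\langle h_0,h_2\rangle,0). \]
This says that $\xi_0=\kappa(\langle h_0,h_2\rangle,0)$ is fixed by $\gamma$.

It remains to compute $\Phi(\xi_0)$. Let $\rho_\pm=\langle h_0,h_2,b_\pm\rangle$.
The only cone of $P$ containing $\rho_\pm$ is the maximal cone
$\sigma_\pm=\langle\rho_\pm,v_0\rangle$. Lemma~\ref{koszul} gives
\[
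\Phi(G_{\rho_\pm})\simeq C(P,\uHom(G_{b_+},\cO_{\rho_\pm}))
=\Hom_{R_{\sigma_\pm}}\bigl((G_{b_+})_{\sigma_\pm},\,k[x_{v_0}]\bigr).
\]
On $\sigma_-$ the factorization $G_{b_+}$ is contractible, so this complex is
acyclic. On $\sigma_+$ it is the rank one factorization $W=x_{b_+}\cdot x_{v_0}$.
Up to shifts and sign, the complex is then
$k[x_{v_0}]\xrightarrow{x_{v_0}}k[x_{v_0}]$, whose cohomology is one-dimensional.
Thus $\Phi(\xi_0)=\pm1$, and we take $\xi=\pm\xi_0$.
\end{proof}

\section{The motive of the orbit category}

\begin{lemma}\label{bhs}
For any dg category $\cD$ with an automorphism $g$, the cone of
$1-g\colon U(\cD)\to U(\cD)$ is a direct summand of $U(\cD/g)$.
\end{lemma}

\begin{proof}
Let $\cD_+\subset\cD/g$ have the Hom complexes $\bigoplus_{n\geq0}\cD(x,g^ny)$.
Let $i\colon\cD\to\cD_+$ and $\epsilon\colon\cD_+\to\cD$ be the inclusion of the
part with $n=0$ and the projection onto it. We use the same letters for extension
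of scalars. Let $i^*$ and $\epsilon^*$ denote restriction of scalars. Then
$\epsilon i=\id$ and $i^*\epsilon^*=\id$.

The identity of $gy$, placed in the summand $n=1$, is a morphism
$z_y\colon gy\to y$ in $\cD_+$. Its cone is $\epsilon^*y$. Let
$\cT\subset\Perf(\cD_+)$ be the thick subcategory generated by these cones, and
let $\iota$ be its inclusion. The $z_y$ become invertible in $\cD/g$. Moreover,
the $\cD_+$-module $(\cD/g)(-,y)$ is the colimit of the representable modules
\[ y\xrightarrow{\,z\,}g^{-1}y\xrightarrow{\,z\,}g^{-2}y\to\cdots. \]
So this module is right orthogonal to $\cT$, and the cone of the map to it from
$y$ lies in the localizing subcategory generated by $\cT$. It is therefore the
Bousfield localization of $y$. By the Thomason--Neeman theorem
\cite[Theorem~2.1]{Ne}, $\Perf(\cD/g)$ is the idempotent completion of
$\Perf(\cD_+)/\cT$. Hence $U(\cD/g)=\Cone(U(\iota))$.

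The functor $i^*$ maps $\cT$ to $\Perf(\cD)$, since $i^*\epsilon^*=\id$. As over
a twisted polynomial ring, every $\cD_+$-module $M$ has the functorial resolution
\[ 0\to i\,g\,i^*M\to i\,i^*M\to M\to0. \]
By additivity, $\iota=i\,(1-g)\,i^*$ in $\Mot(k)$. Therefore
\[ \iota\,\epsilon^*=i\,(1-g),\qquad \epsilon\,\iota=(1-g)\,i^*. \]
These equations exhibit $1-g$ as a retract of $\iota$. Apply Lemma~\ref{retract}.
\end{proof}

\begin{theorem}\label{torus}
Let $\varphi$ be an autoequivalence of a smooth proper dg category $\cB$. Then the
cone of $1-\varphi\colon U(\cB)\to U(\cB)$ lies in $\NChow(k)$.
\end{theorem}

\begin{proof}
We first reduce to the case of an automorphism. On a cofibrant model $\cB'$ of
$\Perf(\cB)$, the autoequivalence is represented by a dg functor $\cB'\to\cB'$
which is a quasi-equivalence \cite{To}. The colimit of $\cB'\to\cB'\to\cdots$
along this dg functor is quasi-equivalent to $\cB'$, and the induced dg functor on
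the colimit is strictly invertible.

So let $\varphi$ be an automorphism. Proposition~\ref{class} gives morphisms
$\xi\colon\one\to U(\cC)$ and $\Phi\colon U(\cC)\to\one$ with $\Phi\xi=1$,
$\gamma\xi=\xi$ and $\Phi\gamma=\Phi$. Tensoring them with $U(\cB)$ exhibits
$1-\varphi$ as a retract of the endomorphism $1-\gamma\otimes\varphi$ of
$U(\cC\otimes\cB)$. By Lemmas~\ref{retract} and~\ref{bhs}, $\Cone(1-\varphi)$ is a
direct summand of $U(\cA(\cB,\varphi))$. The category $\cA(\cB,\varphi)$ is smooth
and proper by Theorem~\ref{sp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $\cB=k$ and $\varphi=\id$ in the preceding proof. Then $\cC/\gamma$ is smooth
and proper, and $\Cone(0)=\one\oplus\one[1]$ is a direct summand of its motive. Put
\[ \cA=(\cC/\gamma)^\op. \]
By duality, $\one[-1]$ is a direct summand of $U(\cA)$.

(1) The motive $\one[-n]$ is a direct summand of $U(\cA^{\otimes n})$. By
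\eqref{corep}, $\End(\one)=\Z$ is a direct summand of $K_{-n}(\cA^{\otimes n})$.

(2) A fully faithful functor $F$ from $\cA$ to a proper dg category $\cE$ has a
right adjoint, and $F^RF\simeq\id$. So $K_{-1}(\cE)\neq0$. But $K_{-1}$ vanishes
for regular noetherian schemes. It also vanishes for every small stable category
with a bounded $t$-structure \cite[Theorem~1.1]{AGH}.

(3) The object $\one[-1]$ is invertible, so it is nonzero in $\NNum(k)_\Q$. For
$Y$ smooth and proper, $\Hom(\one[-1],U(Y))=K_{-1}(Y)=0$. This remains true with
rational coefficients and modulo numerical equivalence.
\end{proof}

\section{Arbitrary cones}

We now find the cone of any morphism inside the cone of $1-\Se$, where $\Se$ is
the Serre functor of a suitable gluing.

\begin{proof}[Proof of Theorem~\ref{B}]
The subcategory $\NChow(k)$ is closed under finite sums, direct summands and
tensor products. It contains $\one[\pm1]$ by Theorem~\ref{A} and duality, so it is
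closed under shifts. Every morphism in it is a retract of an endomorphism $f$ of
$U(\cB_0)$ for some smooth proper $\cB_0$. By Lemma~\ref{retract} it suffices to
show that $\Cone(f)\in\NChow(k)$.

The ring $\Lambda=\End(U(\cB_0))$ is the Grothendieck ring of perfect bimodules.
Let $s\in\Lambda$ be the class of the Serre functor. Taking right adjoints is
exact, so $x^\dagger=x^Rs$ defines an additive map $\Lambda\to\Lambda$. We have
$1^\dagger=s$ and $s^\dagger=1$. Hence $\delta=1-s$ satisfies
$\delta^\dagger=-\delta$.

Choose perfect bimodules $F_{12},F_{13},F_{23}$ with classes $\delta+f$, $\delta$
and $\delta$ respectively. Define a dg category $\cB$ with objects $(a,x)$, for
$a\in\{1,2,3\}$ and $x\in\cB_0$, by
\[
\cB((a,x),(b,y))=
\begin{cases}
\cB_0(x,y)&a=b,\\ F_{ab}(x,y)&a<b,\\ 0&a>b.
\end{cases}
\]
Composition is given by the bimodule structures and by the zero map
$F_{23}\otimes F_{12}\to F_{13}$. This category is proper. It is smooth because
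the gluing of two smooth categories along a perfect bimodule is smooth
\cite[Theorem~3.24]{LS}. We apply this twice; the second gluing bimodule is
perfect because its values have finite-dimensional cohomology.

Let $i_a\colon\cB_0\to\cB$ be the three inclusions. They form a semiorthogonal
decomposition, so $I=(i_a)\colon U(\cB_0)^3\to U(\cB)$ is an isomorphism. Put
$J=(i_a^R)\colon U(\cB)\to U(\cB_0)^3$. The matrix $JI=(g_{ab})$ is upper
unitriangular, with $g_{ab}=[F_{ab}]$ for $a<b$. So $J$ is an isomorphism as well.
We have
\[
i_a^R\,\Se_\cB\,i_b\simeq i_a^R\,i_b^{RR}\,\Se_{\cB_0}
\simeq(i_b^Ri_a)^R\,\Se_{\cB_0},
\]
and this functor has class $g_{ba}^\dagger$. Therefore
\[
J(1-\Se_\cB)I=(g_{ab}-g_{ba}^\dagger)=
\begin{pmatrix}
\delta&\delta+f&\delta\\ \delta-f^\dagger&\delta&\delta\\ \delta&\delta&\delta
\end{pmatrix}.
\]
Subtract the third row from the first two rows, and then the third column from the
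first two columns. The result is
\[
\begin{pmatrix}0&f&0\\-f^\dagger&0&0\\0&0&\delta\end{pmatrix}.
\]
Thus $\Cone(1-\Se_\cB)\cong\Cone(f)\oplus\Cone(f^\dagger)\oplus\Cone(\delta)$. The
left side lies in $\NChow(k)$ by Theorem~\ref{torus}, and hence so does $\Cone(f)$.
\end{proof}

\section{Numerical motives and the conjectures}

Recall that $\NNum(k)_\Q$ is the idempotent completion of $\NChow(k)_\Q/\cN$,
where $\cN$ consists of the morphisms $\psi$ with $\mathrm{tr}(\psi'\psi)=0$ for
all $\psi'$. In characteristic zero it is abelian semisimple
\cite[Theorem~1.10]{MT1}. In that case traces can be computed on Hochschild
homology over $k$, which is an exact symmetric monoidal functor on $\Mot(k)$.

\begin{proof}[Proof of Theorem~\ref{C}]
We work with rational coefficients. Let $V=\Hom(\one[1],\one)=k^\times\otimes\Q$.
This space is infinite-dimensional, since the prime numbers are independent in it.
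A \emph{representation} is a linear map $\alpha\colon A\to B\otimes V$, where $A$
and $B$ are finite-dimensional $\Q$-vector spaces. A morphism of representations
is a compatible pair of linear maps. Each $\alpha$ gives a triangle
\[
A\otimes\one[1]\xrightarrow{\ \alpha\ }B\otimes\one\to M_\alpha\to A\otimes\one[2].
\]
After clearing denominators, Theorem~\ref{B} shows that $M_\alpha\in\NChow(k)_\Q$.

Since $K_{-1}(k)=K_{-2}(k)=0$, every morphism $M_\alpha\to M_{\alpha'}$ extends
uniquely to a morphism of these triangles. It thus determines a morphism
$\alpha\to\alpha'$. Every morphism of representations arises in this way, by the
axioms of a triangulated category. Suppose $\psi,\psi'\in\End(M_\alpha)$ both
induce zero on $\alpha$. Then $\psi$ factors through
$M_\alpha\to A\otimes\one[2]$, and the composite of $\psi'$ with this map is zero.
So $\psi\psi'=0$. Hence $\End(M_\alpha)\to\End(\alpha)$ is surjective with
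square-zero kernel.

Let $\alpha$ be indecomposable. Then $\End(M_\alpha)$ is a local ring with
nilpotent radical. Nilpotent endomorphisms have trace zero, so $\cN$ contains the
radical. The identity has trace $\dim A+\dim B\neq0$, so $\cN(M_\alpha,M_\alpha)$
equals the radical. The endomorphism ring of $M_\alpha$ in $\NNum(k)_\Q$ is
therefore the division algebra $\End(\alpha)/\mathrm{rad}$, and $M_\alpha$ is
simple. If $\alpha'$ is also indecomposable, a numerical isomorphism
$M_\alpha\cong M_{\alpha'}$ and its inverse lift to morphisms whose composites are
units modulo the radicals. So the lifts are isomorphisms, and
$\alpha\cong\alpha'$.

Finally, choose independent elements $a_0,\dots,a_n\in V$. Send a
finite-dimensional $\Q\langle x_1,\dots,x_n\rangle$-module $A$ to the
representation
\[ \id\otimes a_0+\sum_{j=1}^nx_j\otimes a_j\colon A\to A\otimes V. \]
This functor is fully faithful, which gives the injection. If $\Delta$ is a
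finite-dimensional division algebra, write $\Delta^\op$ as a quotient of a free
algebra. The left module $\Delta^\op$ is then indecomposable with endomorphism
algebra $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\cA$ be as in Theorem~\ref{A}.

(1) Let $k=\mathbb F_q$. The conjecture asserts in particular that the eigenvalues
of the cyclotomic Frobenius on $TP_0(\cB)[1/p]$ are algebraic numbers of complex
absolute value $1$, for every smooth proper $\cB$. Let $Y$ be an elliptic curve
and put $\cB=\cA\otimes\Perf(Y)$. Then $U(Y)[-1]$ is a direct summand of $U(\cB)$.
Topological Hochschild homology induces an exact functor from $\Mot(k)$ to
cyclotomic $THH(k)$-modules. Hence $TP_1(Y)[1/p]$ is a direct summand of
$TP_0(\cB)[1/p]$, compatibly with Frobenius. This summand is
$H^1_{\mathrm{crys}}(Y)$ up to a Tate twist \cite{Ta2}. Its eigenvalues have
absolute value in $q^{1/2+\Z}$, and so not $1$.

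(2) Conjecture D asserts that a numerically trivial class in $K_0(\cB)_\Q$ has
zero Chern character in $HP_0(\cB)$. The nilpotence conjecture asserts that some
tensor power of such a class vanishes. Let $a\colon\one[1]\to\one$ be the class of
$2\in K_1(k)$, and complete it to a triangle
\[ \one[1]\xrightarrow{\ a\ }\one\xrightarrow{\ \eta\ }M\to\one[2]. \]
By Theorem~\ref{B}, $M$ is a direct summand of $U(\cB)$ for some smooth proper
$\cB$, so we may regard $\eta$ as a class in $K_0(\cB)$. For any
$\psi\colon U(\cB)\to\one$, the integer $n=\psi\eta$ satisfies $na=0$. Since $a$
has infinite order, $n=0$. Thus $\eta$ is numerically trivial.

On the other hand, $a$ acts by zero on $HH$ and on $HP$, because $HH_*(k)$ and
$HP_*(k)$ are concentrated in even degrees. So $\eta$ has nonzero Chern character
in both $HP_0(\cB)$ and $HH_0(\cB)$. By the K\"unneth formula for $HH$, no tensor
power of $\eta$ vanishes rationally.

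(3) The motive $\one[-2]$ is the image of an idempotent endomorphism of
$U(\cA^{\otimes2})$, and this idempotent is the class of a functor. Suppose that
$HP_0(\cA^{\otimes2})$, with its Hodge filtration, were a pure $\Q$-Hodge
structure of weight zero on which functors act. The image of the idempotent would
be a Hodge structure of weight zero and rank one, so it would have type $(0,0)$.
But type $(0,0)$ corresponds to $HH_0$, and the Hochschild homology of $\one[-2]$
lies in $HH_{-2}$. This is a contradiction.
\end{proof}

\end{document}
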